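\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathfrak B}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\USp}{\operatorname{USp}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

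\title[Frobenius traces for powers up to $g\sqrt q/e$]
{Frobenius traces in the hyperelliptic ensemble for powers up to $g\sqrt q/e$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Theta$ be the Frobenius class of a random hyperelliptic curve of large
genus $g$ over a fixed field $\fq$. Rudnick found the mean of $\tr\Theta^n$ for
$n$ almost up to $4g$, and homological stability has since given longer ranges
when $q$ is extremely large. We determine the mean, with exponentially small
error, for $n\le 2\sigma g$ and any $\sigma$ below an explicit number
$\sigma(q)=1+\sqrt q/(2e)+O(q^{-1/2})$. This passes $4g$ for every odd
$q\geq 37$. For such $q$ the Katz--Sarnak conjecture on the one-level density
follows, with all lower order terms, for Fourier support in
$(-\sigma(q),\sigma(q))$.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a fixed odd prime power, and let $\mathcal H_{2g+1}$ be the set of
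monic squarefree polynomials of degree $2g+1$ in $\fq[t]$, where $g\ge1$. Each
$Q\in\mathcal H_{2g+1}$ defines a curve $Y^2=Q(t)$ of genus $g$, with zeta
function
$$\frac{\det(I-u\sqrt q\,\Theta_Q)}{(1-u)(1-qu)}\;.$$
Here $\Theta_Q$, the Frobenius class, is a conjugacy class in $\USp(2g)$. We
write $\ave{\,\cdot\,}$ for the average over $\mathcal H_{2g+1}$. When $g$ is
fixed and $q\to\infty$ these classes are equidistributed \cite{KS}. We are
concerned with the mean of $\tr\Theta_Q^n$ when $q$ is fixed and $g\to\infty$.

Let $\eta_n$ be $1$ for even $n$ and $0$ for odd $n$. The Haar average of
$\tr U^n$ is $-\eta_n$ for $0<n\le 2g$, and zero for $n>2g$. Put
$$\mathcal M_g(n)=\int_{\USp(2g)}\tr U^n\,dU+\eta_n c_{n/2}
-\frac{\mathbf 1_{n=2g}}{q-1}\;,\qquad
c_k=\frac1{q^k}\sum_{\deg P\mid k}\frac{\deg P}{|P|+1}\;,$$
where $P$ runs over monic irreducibles and $|P|=q^{\deg P}$. Rudnick
\cite[Theorem 1]{Rudnick} proved that for $n>0$,
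\begin{equation}\label{rudnick}
\ave{\tr\Theta_Q^n}=\mathcal M_g(n)+O_q\big(nq^{n/2-2g}+gq^{-g}\big)\;,
\end{equation}
and raised the problem of treating $n>4g$. Finer lower order terms
\cite{BF,BFK} and versions for other families \cite{Chinis,BCDGL} were obtained
afterwards. For the hyperelliptic ensemble these stay below $4g$.

The barrier was passed by Wang \cite{Wang}, building on the work of
Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and the uniform
homological stability theorem of Miller, Patzt, Petersen and Randal-Williams
\cite{MPPRW}. His results reach any fixed multiple of $g$ once $q$ is large
enough. For the relevant ratio of two L-functions,
\cite[Theorem 1.1]{Wang} is stated for $q\ge 2^{4044}$ and at distance
$q^{-1/4032}$ from the critical line, so the admissible ratio $n/g$ is a very
small power of $q$.

Our main result is the following bound.

\begin{thm}\label{main}
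Let $x,y$ be real numbers such that
\begin{equation}\label{conditions}
x,y>q^{-1/2},\qquad x+y+xy<1,\qquad x^2y<q^{-1/2}\;.
\end{equation}
Then for all $g\geq1$ and all $n>2g$,
$$\ave{\tr\Theta_Q^n}\ll_{q,x,y}\frac{n^2\,q^{-g}}{x^{2g}\,y^{\,n-2g}}\;.$$
\end{thm}

The factor $q^{-g}$ is square root cancellation over the ensemble. To describe
the range which results, define $\sigma(q)=1+s$, where $s>0$ is the solution of
\begin{equation}\label{def sigma}
\arsinh s+s\arsinh\frac1s=\frac12\log q\;.
\end{equation}
The left side increases with $s$. It equals $\log(3+2\sqrt2)$ at $s=1$, and is
$\log(2s)+1+O(s^{-2})$ for large $s$. Hence, for odd prime powers $q$,
$$\sigma(q)>2\iff q\ge37,\qquad\quad
\sigma(q)=1+\frac{\sqrt q}{2e}+O(q^{-1/2})\;.$$
For example $\sigma(37)=2.04\ldots$, $\sigma(125)=3.01\ldots$ and
$\sigma(1009)=6.82\ldots$

\begin{cor}\label{range}
Let $q\ge37$ and $\sigma<\sigma(q)$. There is $\delta=\delta(q,\sigma)>0$ such
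that
$$\ave{\tr\Theta_Q^n}=\mathcal M_g(n)+O_{q,\sigma}(q^{-\delta g})\;,
\qquad 0<n\le 2\sigma g\;.$$
\end{cor}

Other choices of $x,y$ trade range for savings. Thus for $q\ge37$ we may take
$x=q^{-1/4}$, $y=1-2x$, and get the bound
$n^2q^{-g/2}(1-2q^{-1/4})^{2g-n}$ for all $n>2g$.

The proof does not use homological stability. Stability and vanishing theorems
(see also \cite{ES,Ma}) control cohomology in a range of degrees, and the
remaining degrees are then estimated together. We estimate each Betti number
according to its degree. These numbers turn out to be bounded by the number of
words with a prescribed number of Lyndon factors. Words with many factors are
rare, so the cohomology far from the middle degree is too small to matter. Most
of the work goes into removing the shortest Lyndon words, for which this
reasoning fails.

Several tools are borrowed. The sheaves we use are those attached to multiple
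Dirichlet series by Diaconu and Pa\c sol \cite{DP} and Sawin \cite{Sawin}. The
passage to braided Hopf algebras is due to Ellenberg, Tran and Westerland
\cite{ETW} and to Kapranov and Schechtman \cite{KaS}, and was applied to such
series by Sawin and Whitehead \cite{SW}. The basis of Lyndon words is
Kharchenko's \cite{Kh}. Bounding homology by degenerating an algebra is a
familiar device \cite{Anick,GK}, and Lemma~\ref{freeness} is modelled on a
theorem of Adams and Margolis \cite{AM}.

\subsection{Application: low-lying zeros}
Let $f$ be an even Schwartz function. If $U\in\USp(2g)$ has eigenvalues
$e^{i\theta_j}$, its one-level density is
\begin{equation}\label{def Z}
Z_f(U)=\sum_{j=1}^{2g}\sum_{k\in\Z}
f\Big(2g\Big(\frac{\theta_j}{2\pi}-k\Big)\Big)
=\widehat f(0)+\frac1g\sum_{n\ge1}\widehat f\Big(\frac n{2g}\Big)\tr U^n\;.
\end{equation}
The conjecture of Katz and Sarnak \cite{KS-BAMS} predicts that
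\begin{equation}\label{KS conj}
\lim_{g\to\infty}\ave{Z_f}
=\int_{-\infty}^\infty f(v)\Big(1-\frac{\sin2\pi v}{2\pi v}\Big)dv\;.
\end{equation}
This is known when $\widehat f$ is supported in $(-2,2)$ \cite{Rudnick}, and
for any compact support when $q$ is large enough in terms of it \cite{Wang}.
Inserting Corollary~\ref{range} in \eqref{def Z}, and noting that
$c_k\ll kq^{-k}$, we obtain:

\begin{cor}\label{density}
Let $q\geq37$, and let $\widehat f$ be supported in $(-\sigma(q),\sigma(q))$.
Then for some $\delta>0$,
$$\ave{Z_f}=\int_{\USp(2g)}Z_f(U)\,dU
+\frac1g\sum_{k\ge1}c_k\widehat f\Big(\frac kg\Big)
-\frac{\widehat f(1)}{g(q-1)}+O_{q,f}(q^{-\delta g})\;.$$
In particular \eqref{KS conj} holds.
\end{cor}

We do not prove \eqref{KS conj} for unrestricted support, and we obtain no new
range for $q\le31$. The condition $x+y+xy<1$ comes from the ranks of the local
systems involved. We expect that a range of larger order than $g\sqrt q$ would
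require cancellation among Frobenius eigenvalues within a single cohomology
group.

\section{A Nichols algebra}\label{sec:nichols}
This section sets up the algebra which will compute our cohomology groups.

\subsection{}
We work with complex vector spaces graded by $\Z^3$. Degrees are written
$\alpha=(j,\beta,m)$, and $|\alpha|=j+\beta+m$. The braiding is
$u\otimes v\mapsto b(\deg u,\deg v)\,v\otimes u$, where $b$ is the bicharacter
with matrix
$$\begin{pmatrix}-1&i&1\\ i&-1&i\\ 1&i&1\end{pmatrix},\qquad i=\sqrt{-1}\;.$$
Thus
\begin{equation}\label{self braiding}
b(\alpha,\alpha)=(-1)^{j+\beta+\beta(j+m)}\;.
\end{equation}
Hopf algebras are taken in this braided category. They are graded by
$\Z_{\ge0}^3$, with finite dimensional components and with $\C$ in degree zero.
We write $H_A(T_1,T_2,T_3)$ for the Hilbert series of $A$, and
$\Tor^A_{r,\alpha}$ for the part of $\Tor_r^A(\C,\C)$ of degree $\alpha$.

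Let $V$ have basis $\xi_1,\xi_2,\xi_3$, whose degrees are the standard basis of
$\Z^3$. Let $T_*(V)$ be the quantum shuffle algebra of $V$. Its coproduct is
deconcatenation, so its space of primitive elements is $V$. The Nichols algebra
$\BB$ is the subalgebra of $T_*(V)$ generated by $V$.

Equivalently, $\BB$ is the quotient of the tensor algebra by the radical of the
following form. The pairing of two words is a sum over all bijections between
their positions which match equal letters. A bijection contributes the product
of $b(\deg\xi,\deg\xi')$ over the pairs of letters $\xi,\xi'$ whose order it
reverses. In particular
\begin{equation}\label{quadratic}
\xi_1^2=0,\qquad \xi_1\xi_3=\xi_3\xi_1,\qquad \xi_2^2=0\qquad\text{in }\BB\;.
\end{equation}

\subsection{Degrees with $\beta\le2$}
Put
\begin{equation}\label{def H}
H=\frac{(1+T_1)(1+T_2)(1+T_1T_2)}{1-T_3(1+T_2+T_1T_2)}\;.
\end{equation}

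\begin{lem}\label{low degree}
We have $H_\BB\equiv H \bmod T_2^3$. Moreover
$(\xi_1\xi_2)^2=(\xi_2\xi_1)^2$ in $\BB$.
\end{lem}

\begin{proof}
The $\beta$ letters $\xi_2$ divide a word into gaps numbered $0,\dots,\beta$.
Modulo the first two relations in \eqref{quadratic}, the words of degree
$(j,\beta,m)$ therefore span $\bigwedge^j\C^{\beta+1}\otimes\Sym^m\C^{\beta+1}$.

Fix the bijection on the letters $\xi_2$. A letter $\xi_1$ or $\xi_3$ sent from
gap $k$ to gap $l$ picks up a factor $i$ for each $\xi_2$ that it crosses. Call
the product of these factors $\Gamma_{kl}$. Summing over the remaining choices
gives a determinant times a permanent, which is the form induced by $\Gamma$ on
$\bigwedge^j\otimes\Sym^m$.

For the order preserving bijection, $\Gamma_{kl}=i^{|k-l|}$, an invertible
matrix. With $p=1+T_1$ and $\lambda=(1-T_3)^{-1}$, the coefficients of $1$ and
$T_2$ in $H_\BB$ are thus $p\lambda$ and $p^2\lambda^2$.

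For $\beta=2$ there is also the transposition. It carries the sign $-1$, and its
matrix $\Gamma'$ is obtained from $\Gamma$ by changing the central entry from
$1$ to $-1$. The central entry of $\Gamma^{-1}$ is zero, so
$\tau=\Gamma^{-1}\Gamma'$ is unipotent, with Jordan blocks of sizes $2$ and $1$.
The radical of our form is the space of $\tau$-invariants in
$\bigwedge^j\C^3\otimes\Sym^m\C^3$. For the block $\C^2$, the invariants in
$\Sym^a\C^2$ have dimension $1$, and those in $\C^2\otimes\Sym^a\C^2$ have
dimension $\min(2,a+1)$. So the radical has Hilbert series
$$p\lambda\big((1+T_1^2)\lambda+T_1(2\lambda-1)\big)
=p\lambda(p^2\lambda-T_1)\;.$$
Subtracting this from $p^3\lambda^3$, the coefficient of $T_2^2$ in $H_\BB$ is
$p\lambda(T_1+T_3p^2\lambda^2)$. All three coefficients agree with those of
$$H=p\lambda\,\frac{1+pT_2+T_1T_2^2}{1-T_3p\lambda T_2}\;.$$

Finally, $(\xi_1\xi_2)^2$ and $(\xi_2\xi_1)^2$ span $\BB$ in degree $(2,2,0)$,
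and the four pairings between them all equal $2$. Their difference is therefore
in the radical.
\end{proof}

\subsection{The part with $m=0$}
Let $R\subset\BB$ be the Hopf subalgebra generated by $\xi_1,\xi_2$. By
\eqref{quadratic} and Lemma~\ref{low degree}, it has the basis
$$1,\quad \xi_1,\quad\xi_2,\quad \xi_1\xi_2,\quad\xi_2\xi_1,\quad
\xi_1\xi_2\xi_1,\quad\xi_2\xi_1\xi_2,\quad\omega=(\xi_1\xi_2)^2\;.$$
Its socle is $\C\omega$, so $R$ is self-injective. The element
$\xi_{12}=\xi_1\xi_2-i\xi_2\xi_1$ satisfies
\begin{equation}\label{xi12}
\xi_1\xi_{12}\xi_2=-i\omega,\qquad
\Delta\xi_{12}=\xi_{12}\otimes1+2\xi_1\otimes\xi_2+1\otimes\xi_{12}\;.
\end{equation}
Each $E\in\{\xi_1,\xi_2,\xi_{12}\}$ has square zero, and multiplication by $E$
on either side has rank four. Thus $R$ is free over the two dimensional algebra
$\C[E]$.

\subsection{Splitting off $R$}\label{sec:split}
Let $A\supset\BB$ be a Hopf algebra which equals $\BB$ in the degrees with
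$m\le1$. It projects onto $R$, so by Radford's theorem \cite{Radford} it is a
smash product $A=K\# R$. Here $K$, the algebra of coinvariants, is a Hopf
algebra in the category of Yetter--Drinfeld modules over $R$, and $R$ acts on
it by the braided adjoint action. Write $K=\bigoplus_m K_m$, according to the
third degree.

Then $K_0=\C$, and $W:=K_1$ is the $R$-module generated by $\xi_3$. It lies in
degrees with $\beta\le2$, so Lemma~\ref{low degree} gives
$H_W=T_3(1+T_2+T_1T_2)$. Hence $W$ has the basis
$$v_1=\xi_3,\qquad v_2=\xi_2\cdot v_1,\qquad v_3=\xi_1\cdot v_2\;,$$
and all other products $\xi_k\cdot v_l$ with $k=1,2$ vanish. The degrees
$$\gamma_1=(0,0,1),\qquad\gamma_2=(0,1,1),\qquad\gamma_3=(1,1,1)$$
of these vectors are linearly independent, and $b(\gamma_k,\gamma_k)=1$.

Let $C^{(m)}$ be the part of the bar complex of $K$ with third degree $m$:
$$C^{(m)}_r=\bigoplus_{\substack{m_1+\dots+m_r=m\\ m_1,\dots,m_r\ge1}}
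K_{m_1}\otimes\dots\otimes K_{m_r}\;.$$
It is a complex of $R$-modules with homology $\Tor^K$. The bar resolution of
$\C$ over $K$ is a resolution by $A$-modules which are free over $K$, and
therefore
\begin{equation}\label{HS}
\Tor^A_{r,\alpha}=H_r\big(\C\otimes^{\mathbf L}_RC^{(m)}\big)_\alpha\;,
\qquad\alpha=(j,\beta,m)\;.
\end{equation}

\begin{lem}\label{small m}
i) The space $\bigoplus_r\Tor^R_{r,(j,\beta,0)}$ is zero if $\min(j,\beta)$ is
odd. Otherwise it is one dimensional, and lies in $r=\max(j,\beta)$.

ii) The spaces $\bigoplus_r\Tor^\BB_{r,(j,\beta,1)}$ and
$\bigoplus_r\Tor^R_{r,(j+1,\beta,0)}$ have the same dimension.
\end{lem}

\begin{proof}
For $k=1,2$, the module $R\xi_k$ is a shift of
$R/R\xi_k=R\otimes_{\C[\xi_k]}\C$, and $\Tor_r^R(\C,R/R\xi_k)$ is one
dimensional, of degree $r\deg\xi_k$. The exact sequence
$$0\to\C\omega\to R\xi_1\oplus R\xi_2\to R\to\C\to0$$
thus gives $\Tor^R_{r,(j,\beta,0)}\cong\Tor^R_{r-2,(j-2,\beta-2,0)}$ for
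$j,\beta\ge1$. If $j\beta=0$ we may replace $R$ by $\C[\xi_1]$ or $\C[\xi_2]$.
This proves (i).

By \eqref{HS}, the first space in (ii) is a component of $\Tor^R(\C,W)$. The
surjection $R/R\xi_1\to W$ sending $1$ to $v_1$ has kernel
$\C\,\xi_2\xi_1\xi_2$. So the dimension is $1$ if $\beta=0$, and for
$\beta\geq1$ it is the dimension of $\bigoplus_r\Tor^R_{r,(j-1,\beta-2,0)}$.
Now apply (i).
\end{proof}

\section{A sheaf for the quadratic symbol}\label{sec:sheaf}

\subsection{Definitions}
We use $\overline{\mathbb Q}_2$-sheaves, and identify $\overline{\mathbb Q}_2$
with $\C$. Work first over a field of characteristic different from $2$. On the
space of pairs $(F,B)$ of monic polynomials of degrees $n$ and $\beta$, the
square root of
$$\Res(F,B)=\prod_{F(a)=0}B(a)$$
defines a rank one local system on the set where $\gcd(F,B)=1$. Let $\GG$ be its
intersection complex, shifted so that it is in degree zero on that set.

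For $\alpha=(j,\beta,m)$, let $X_\alpha$ be the affine space of triples
$(D,B,M)$ of monic polynomials of degrees $j,\beta,m$. Let
$\iota:Y_\alpha\to X_\alpha$ be the open set where $M$ is squarefree, and put
$\nu(D,B,M)=(DM,B)$. On $Y_\alpha$ define
$$\FF_\alpha=\nu^*\GG\otimes\sgn\;,$$
where $\sgn$ is the local system given by the square root of the discriminant
of $M$.

\begin{prop}\label{dictionary}
The following hold over $\overline{\mathbb F}_q$.

i) The stalk of $\GG$ at $(F,B)$ is zero unless $\gcd(F,B)$ is a square. In
that case it is one dimensional, in degree $\deg\gcd(F,B)$.

ii) There is a Hopf algebra $A$, independent of $q$, with
$\BB\subset A\subset T_*(V)$, such that for all $r$ and $\alpha$
$$\dim H_c^{|\alpha|+r}(Y_\alpha,\FF_\alpha)=\dim\Tor^A_{r,\alpha}\;.$$
Its Hilbert series is $H$, and it equals $\BB$ in all degrees with $m\le1$ or
$\beta\le2$.
\end{prop}

The proof occupies the rest of this section.

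\subsection{Reduction to characteristic zero}
This is the usual specialization argument, cf.\ \cite[\S6.1]{BBD}. We recall why
it applies to every odd characteristic. Let $S=\operatorname{Spec}\Z[1/2]$.
Order the roots, and stratify the resulting affine space over $S$ according to
which roots coincide.

A stratum $Z$ is a space of distinct ordered points on the line. Its
Fulton--MacPherson compactification \cite{FM} is smooth and proper over $S$,
with relative normal crossings boundary. The part lying over a stratum
$Z'\subset\overline Z$ is a union of strata of this compactification. Each of
them is the complement of a relative normal crossings divisor in a smooth proper
$Z'$-scheme. Lisse sheaves are tame along all these divisors, because $S$ has
generic characteristic zero.

It follows from \cite[Th.\ finitude, Appendice]{SGA} that the derived direct
image of a lisse sheaf on $Z$ is lisse on the strata and commutes with base
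change on $S$, and that its compactly supported cohomology is lisse on $S$. By
d\'evissage the same holds for complexes on a locally closed union of strata
which are lisse on each stratum.

Deligne's construction of the intersection complex, by direct images and
truncations, can therefore be performed over $S$ and commutes with passage to
fibres. Taking invariants under permutations of the roots recovers $\GG$, and
likewise the cohomology of $\FF_\alpha$. So all the dimensions in
Proposition~\ref{dictionary} may be computed over $\C$, where we now work.

\subsection{The theorem of Kapranov and Schechtman}
A factorizable perverse sheaf is a sequence of perverse sheaves on the spaces
$\Sym^N\C$, with values in our braided category and constructible for the
stratification by multiplicities, together with coherent isomorphisms expressing
them as external products near a sum of disjoint divisors. We need the following
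results from \cite[\S3.3]{KaS}.

\begin{itemize}
\item[(a)] There is an equivalence $A\mapsto L(A)$ between connected graded
braided Hopf algebras and factorizable perverse sheaves. The $N$-th component of
$A$ is recovered from the $N$-th component of $L(A)$ by an exact functor.
\item[(b)] The stalk of $L(A)$ at the origin has cohomology $\Tor_r^A(\C,\C)$ in
degree $-r$.
\item[(c)] $L(\BB)$ and $L(T_*(V))$ are the intermediate extension and the full
direct image, from the space of distinct points, of the local system
$V^{\otimes N}$, twisted by the sign character and placed in degree $-N$.
\end{itemize}

The degree $\alpha$ part of the local system in (c) is the direct image, under
the finite map $(D,B,M)\mapsto DBM$, of a rank one local system
$\mathcal L_\alpha$ on the set where $DBM$ is squarefree. We read off its
monodromy from $b$. Exchanging two roots of $D$, $B$ or $M$ acts by $1$, $1$ or
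$-1$ respectively. A loop of a root of $B$ around a root of $DM$ acts by $-1$,
and a loop of a root of $D$ around a root of $M$ acts trivially. Hence
$\mathcal L_\alpha$ is the restriction of $\FF_\alpha$.

Let $\IC_\alpha$ be the perverse intermediate extension of $\mathcal L_\alpha$
to $X_\alpha$. By (b) and (c), its stalk at the origin has cohomology
$\Tor^\BB_{r,\alpha}$ in degree $-r$. Near any other point it is an external
product over the distinct roots. Since $\GG=\IC_{(n,\beta,0)}[-n-\beta]$,
part (i) of the proposition follows from Lemma~\ref{small m}(i).

\subsection{Identifying $\FF_\alpha$}
We claim that
\begin{equation}\label{F is IC}
\FF_\alpha[\,|\alpha|\,]\cong\iota^*\IC_\alpha\;.
\end{equation}
Let $\GG'$ be the intersection complex on $X_\alpha$ attached to the square root
of $\Res(DM,B)$, normalized like $\GG$. As $\sgn$ is lisse on $Y_\alpha$, we
must show that $\nu^*\GG\cong\GG'$ there.

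The map $\nu$ is finite and surjective on $X_\alpha$. Thus $\nu_*\GG'$ is the
intersection complex of a local system with finite monodromy, and the natural
map on a dense open set extends uniquely to a split injection
$\GG\to\nu_*\GG'$. By adjunction we get a map $\nu^*\GG\to\GG'$. By uniqueness
it respects the local product decompositions.

It therefore suffices to show that this map is an isomorphism at the origin when
$m\le1$. For $m=0$ there is nothing to prove. For $m=1$, the origin is the only
point in its fibre, so the map on stalks is a split injection. The two stalks
have the same dimension by Lemma~\ref{small m}(ii). This proves
\eqref{F is IC}.

\subsection{The algebra $A$}
Since $\iota$ is an affine open immersion, $R\iota_*$ is exact on perverse
sheaves. Hence $\mathcal P_\alpha=R\iota_*\iota^*\IC_\alpha$ is a perverse sheaf
which contains $\IC_\alpha$ and is contained in the full direct image of
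$\mathcal L_\alpha[\,|\alpha|\,]$. Whether $M$ is squarefree can be tested at
each root separately, so the factorization isomorphisms preserve these
subsheaves.

Their direct images on the spaces $\Sym^N\C$ thus form a factorizable perverse
sheaf. By (a) and (c) it is $L(A)$ for a Hopf algebra $A$ with
$\BB\subset A\subset T_*(V)$. For $m\le1$ we have $Y_\alpha=X_\alpha$, so
$A_\alpha=\BB_\alpha$.

Scaling the roots contracts $X_\alpha$ to the origin and preserves the strata.
The stalk of $\mathcal P_\alpha$ at the origin is therefore
$R\Gamma(Y_\alpha,\IC_\alpha)$. As $\IC_\alpha$ is self-dual, (b) and
\eqref{F is IC} give
$$\Tor^A_{r,\alpha}\cong H^{-r}(Y_\alpha,\IC_\alpha)
\cong H_c^{|\alpha|+r}(Y_\alpha,\FF_\alpha)^*\;.$$

If $m\ge2$, each stratum of $Y_\alpha$ is finitely covered by a configuration
space of at least two points in $\C$, and so has Euler characteristic zero.
Hence
$$1/H_A=\sum_{r,\alpha}(-1)^r\dim\Tor^A_{r,\alpha}\,T^\alpha$$
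has degree at most one in $T_3$. By \S\ref{sec:split}, it is congruent to
$(1-H_W)/H_R$ modulo $T_3^2$. Therefore $H_A=H_R/(1-H_W)=H$. By
Lemma~\ref{low degree}, the inclusion $\BB\subset A$ is then an equality for
$\beta\le2$. This completes the proof of Proposition~\ref{dictionary}.

\section{An estimate for the Betti numbers}\label{sec:betti}

From now on $A=K\#R$ is the algebra of Proposition~\ref{dictionary}, so that
\begin{equation}\label{HK}
H_K=\frac1{1-H_W}\;.
\end{equation}
Fix $x,y$ satisfying \eqref{conditions}, and put
$$z=\sqrt q,\qquad \wt(j,\beta,m)=x^\beta y^{\,j+m-\beta}\;.$$
The weights of $\gamma_1,\gamma_2,\gamma_3$ are $y$, $x$ and $xy$.

\begin{prop}\label{betti}
Uniformly in $\alpha=(j,\beta,m)$ with $m\ge2$,
$$\sum_r z^r\dim\Tor^A_{r,\alpha}\ll_{q,x,y}\wt(\alpha)^{-1}\;.$$
\end{prop}

\subsection{Lyndon words}
Consider words in a totally ordered alphabet, with the lexicographic order. A
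nonempty word is Lyndon if it is smaller than all its proper nonempty suffixes.
Every word is uniquely a non-increasing product of Lyndon words. If $w<w'$ are
Lyndon then so is $ww'$.

Suppose that a Hopf algebra is generated by homogeneous primitive letters, and
is graded by length as well as by degree. Call a word \emph{reduced} if its
value is not a linear combination of values of greater words of the same length.
The reduced words form a basis, and subwords of reduced words are reduced. For a
reduced Lyndon word $w$, let $h(w)\le\infty$ be the least $h$ such that $w^h$ is
not reduced. Kharchenko's theorem \cite{Kh} (see also \cite[\S1]{Angiono})
gives:
\begin{itemize}
\item The reduced words are exactly the products
$w_1^{n_1}\cdots w_k^{n_k}$, with $w_1>\dots>w_k$ reduced Lyndon words and
$n_l<h(w_l)$.
\item If $h(w)$ is finite, it is the order of $b(\deg w,\deg w)$.
\end{itemize}
The theorem is usually stated as saying that the corresponding products of
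iterated commutators form a basis. The first assertion follows from this by
counting, since every reduced word has the form shown. An infinite alphabet is
allowed if each degree involves only finitely many letters.

By \eqref{self braiding}, in our category $h(w)$ is $2$ or $\infty$. We say
that $w$ is \emph{truncated} if $h(w)=2$.

\subsection{The contribution of $K$}

\begin{lem}\label{K bound}
The sum $\kappa=\sum_{r,\alpha}z^r\wt(\alpha)\dim\Tor^K_{r,\alpha}$ is finite.
\end{lem}

\begin{proof}
Let $\bar A$ be the graded algebra associated to the filtration of $A$ by powers
of its augmentation ideal. It is a Hopf algebra generated by primitive elements,
and it equals $\BB$ when $m\le1$ or $\beta\le2$. Choose a homogeneous basis of
its generators. This consists of $\xi_1,\xi_2,\xi_3$ and of letters with $m\ge2$
and $\beta\ge3$. Order it so that $\xi_1,\xi_2$ are the two largest letters.

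Let $\WW$ be the set of reduced Lyndon words, and $\WW_+$ the subset with $m>0$.
A Lyndon word starts with its smallest letter, so the words of $\WW_+$ are
smaller than the other words of $\WW$. Write $w'\prec w$ if $w'<w$, or if $w'=w$
is truncated.

\emph{Step 1: a bound by chains.} Since $A$ is free over $K$ and
$A\otimes_K\C=R$, we have $\Tor^K(\C,\C)=\Tor^A(\C,R)$. Here $R$ is the quotient
of $A$ by its part with $m>0$. In each degree this group is the homology of a
finite dimensional bar complex, and passing to an associated graded complex can
only increase its dimension. We do so three times.

First we replace $A$ by $\bar A$. The bar complex now has a basis of tuples of
reduced words, and we filter it by the concatenation of the tuple. This replaces
$\bar A$ by the algebra in which the product of two reduced words is their
concatenation if that is reduced, and zero otherwise.

Lastly we filter by the total number of Lyndon factors. Under concatenation this
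number is additive if the last factor of the first word is at least the first
factor of the second. Otherwise factors merge and the number drops. We arrive at
the algebra
$$\mathcal A=\C\langle\WW\rangle/(w'w:\ w'\prec w)\;,$$
with the module $\mathcal A/\bigoplus_{w\in\WW_+}\mathcal Aw$ in place of $R$.

The kernel of $\mathcal A\to\mathcal Aw$ is $\bigoplus_{w'\prec w}\mathcal Aw'$.
So this module has a free resolution whose $r$-th term is indexed by the chains
$w_r\prec\dots\prec w_1$ with $w_1\in\WW_+$. All members of such a chain lie in
$\WW_+$. Writing $\wt(w)$ for $\wt(\deg w)$, we get
\begin{equation}\label{product}
\kappa\le\prod_{\substack{w\in\WW_+\\ h(w)=\infty}}\big(1+z\wt(w)\big)
\prod_{\substack{w\in\WW_+\\ h(w)=2}}\ \sum_{k\ge0}\big(z\wt(w)\big)^k\;.
\end{equation}

Kharchenko's theorem also gives
$$H_K=H_A/H_R=\prod_{w\in\WW_+}\ \sum_{0\le k<h(w)}T^{k\deg w}\;.$$
Comparing with \eqref{HK}, every $w\in\WW_+$ has degree
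$a_1\gamma_1+a_2\gamma_2+a_3\gamma_3$ with integers $a_k\ge0$, and
$$\sum_{w\in\WW_+}\wt(w)\le\frac1{1-x-y-xy}<\infty\;.$$
Thus \eqref{product} is finite provided that $z\wt(w)<1$ for each truncated
$w\in\WW_+$.

\emph{Step 2: no $w\in\WW_+$ with $\beta\le1$ is truncated.} The words
$\xi_1^2$, $\xi_2^2$ and $\xi_3\xi_1$ are not reduced, by \eqref{quadratic}.
Neither is $\xi_3\xi_2\xi_1\xi_2$, because it is the only word starting with
$\xi_3$ in the expansion of the relation $\xi_2\cdot v_3=0$.

So a reduced word with $\beta\le2$ consists of a reduced word of $R$, followed
by a string of the blocks
$$\xi_3,\qquad\xi_3\xi_2,\qquad\xi_3\xi_2\xi_1\;.$$
The generating function of all words of this shape is $H=H_{\bar A}$. Hence
every word of this shape with $\beta\le2$ is reduced. If $w\in\WW_+$ has
$\beta\le1$, it starts with $\xi_3$ and so is a string of blocks. Then $w^2$ is
a string of blocks with $\beta\le2$, and is reduced.

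\emph{Step 3.} Let $w\in\WW_+$ be truncated. By Step 2, $a_2+a_3=\beta\ge2$.
Also $b(\deg w,\deg w)=-1$, so $\deg w$ is not a multiple of $\gamma_2$; that
is, $a_1+a_3\ge1$. Therefore
$$z\wt(w)=zx^{a_2+a_3}y^{a_1+a_3}\le zx^2y<1\;,$$
as required.
\end{proof}

\subsection{Removing the contribution of $R$}
The argument just given does not apply to $A$ itself. The three Lyndon words of
$R$ are truncated, and have $z\wt(w)>1$. We will show that for $m\ge2$ the
homology of $R$ in \eqref{HS} can be exchanged for cohomology, which replaces
these three numbers by their reciprocals.

\begin{lem}\label{freeness}
A finite dimensional graded $R$-module $N$ which is free over each of
$\C[\xi_1]$, $\C[\xi_2]$ and $\C[\xi_{12}]$ is free over $R$.
\end{lem}

\begin{proof}
The hypothesis says that each of the three elements has kernel equal to its
image on $N$. We may assume that $N\ne0$ and ignore the third degree. Among the
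degrees $(j,\beta)$ of $N$, choose one with $j$ minimal and then with $\beta$
maximal. Let $u\ne0$ have this degree.

Then $\xi_2u=0$, so $u=\xi_2v$ with $v$ homogeneous. By minimality of $j$, the
vector $u$ is not in the image of $\xi_{12}$, so $\xi_{12}u\neq0$. This last
vector is not in the image of $\xi_1$, since $(j,\beta+1)$ is not a degree of
$N$. Hence $\xi_1\xi_{12}\xi_2v\ne0$, that is, $\omega v\ne0$.

It follows that $Rv$ is free. It is a graded direct summand, since $R$ is
self-injective, and we conclude by induction on $\dim N$.
\end{proof}

\begin{lem}\label{perfect}
For $m\ge2$, the complex $C^{(m)}$ is quasi-isomorphic to a bounded complex of
finitely generated free graded $R$-modules.
\end{lem}

\begin{proof}
The iterated coproduct of $K$ gives $R$-linear maps $K_m\to W^{\otimes m}$. If
one of them had a kernel, then for the least such $m\geq2$ there would be
nonzero primitive elements in $K_m$. These form a subcomodule over $R$, so the
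coaction is trivial on one of least total degree. That element would be
primitive in $A\subset T_*(V)$, which is impossible. So the maps are injective,
and by \eqref{HK} they are isomorphisms.

For reasons of degree, the braiding of $W$ multiplies $v_k\otimes v_k$ by
$b(\gamma_k,\gamma_k)=1$. So $v_k^m$ maps to $m!\,v_k^{\otimes m}\neq0$, and the
part of $K$ in degrees proportional to $\gamma_k$ is the polynomial ring
$\C[v_k]$. The part of $C^{(m)}$ of degree $m\gamma_k$ is a component of the bar
complex of this ring. It is acyclic because $m\ge2$.

Let $E$ be one of $\xi_1,\xi_2,\xi_{12}$. It sends one basis vector $v$ of $W$
to another, $v'$, and it kills $v'$ and the third basis vector $v_k$. For any
graded $R$-module $N$, the space $(\C v+\C v')\otimes N$ is stable under $E$,
and on it
$$E(u\otimes u')=Eu\otimes u'+b(\deg E,\deg u)\,u\otimes Eu'\;.$$
For $E=\xi_{12}$ this holds because $\xi_1$ kills $v_1$ and $v_3$, so the middle
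term of $\Delta\xi_{12}$ in \eqref{xi12} acts as zero. With differential $E$,
this space is the cone of an isomorphism, and so it is exact. On the quotient
$v_k\otimes N$, the operator $E$ is a nonzero multiple of $1\otimes E$.

By induction, $\ker E/\operatorname{im}E$ is one dimensional on $W^{\otimes m}$.
The component of degree $m\gamma_k$ is a line. It is a $\C[E]$-direct summand,
since $m\gamma_k\pm\deg E$ are not degrees of $W^{\otimes m}$. So the sum of the
other components is free over $\C[E]$. Consequently, over $\C[E]$, the complex
$C^{(m)}$ is the direct sum of an acyclic complex and a complex of free modules
in homological degrees at most $m$.

Now take a resolution $P_\bullet\to C^{(m)}$ by finitely generated free graded
$R$-modules, and let $N$ be the cokernel of $P_{m+2}\to P_{m+1}$. As $R$ is free
over $\C[E]$,
$$\Tor_1^{\C[E]}(\C,N)
=H_{m+2}\big(\C\otimes^{\mathbf L}_{\C[E]}C^{(m)}\big)=0\;.$$
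Thus $N$ is free over each $\C[E]$, and hence over $R$ by
Lemma~\ref{freeness}. The complex $N\to P_m\to P_{m-1}\to\cdots$ has the
required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{betti}}
Let $P_\bullet$ be the bounded complex given by Lemma~\ref{perfect}, and let
$\rho=\deg\omega=(2,2,0)$. Multiplication by $\omega$ is an isomorphism
$$\C\otimes_RP_\bullet\to\Hom_R(\C,P_\bullet)$$
of degree $\rho$. By \eqref{HS} the left side computes $\Tor^A$. Since free
modules are injective, the right side is $\mathbf R\!\Hom_R(\C,C^{(m)})$. We
compute the latter from the minimal free resolution of $\C$, and filter by the
degree in that resolution. This gives
$$\dim\Tor^A_{r,\alpha}\le
\sum_{k,\gamma}\dim\Tor^R_{k,\gamma}\cdot
\dim\Tor^K_{r+k,\,\alpha+\rho+\gamma}\;.$$
Multiplying by $z^r$, summing, and using Lemma~\ref{K bound}, we find
$$\sum_rz^r\dim\Tor^A_{r,\alpha}\le\frac{\kappa}{\wt(\alpha+\rho)}
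\sum_{k,\gamma}\frac{\dim\Tor^R_{k,\gamma}}{z^k\wt(\gamma)}\;.$$
By Lemma~\ref{small m}(i), the last sum is at most
$$\Big(\sum_{k\ge0}\frac1{(zy)^k}+\sum_{k\ge0}\frac{y^k}{(zx)^k}\Big)
\sum_{k\ge0}\frac1{(zx)^{2k}}\;.$$
This converges, because $zx>1$, $zy>1$ and $y<1$. \qed

\section{Character sums over prime powers}

All polynomials in the sums below are monic. With $\Lambda$ the von Mangoldt
function of $\fq[t]$, put
$$\Sigma(\beta;n)=\sum_{\deg F=n}\Lambda(F)\sum_{\deg B=\beta}\leg BF\;.$$

\begin{prop}\label{double sum}
Assume \eqref{conditions}. If $\beta$ is odd and $1\le\beta\le n$, then
$$\Sigma(\beta;n)\ll_{q,x,y}
\frac{n^2\,q^{(n+\beta)/2}}{x^{\beta}\,y^{\,n-\beta}}\;.$$
\end{prop}

\begin{proof}
Let $G(F,B)$ be the trace of Frobenius on the stalk of $\GG$. If $F$ and $B$ are
coprime, it is the quadratic character of $\Res(F,B)$, which is $\leg BF$. The
complex $\GG$ has weights $\le0$ \cite[5.3.2]{BBD}. So by
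Proposition~\ref{dictionary}(i), we have $|G(F,B)|\le|\gcd(F,B)|^{1/2}$, and
$G(F,B)=0$ unless the gcd is a square.

If $F$ is a power of the prime $P$, it follows that
$$\sum_{\deg B=\beta}\Big|G(F,B)-\leg BF\Big|
\le\sum_{k\ge1}|P|^k\frac{q^\beta}{|P|^{2k}}\ll\frac{q^\beta}{|P|}\;.$$
Replacing $\leg BF$ by $G(F,B)$ therefore changes $\Sigma(\beta;n)$ by
$O(nq^\beta)$, which is admissible.

Now use $\Lambda(F)=\sum_{DM=F}\mu(M)\deg D$. By Pellet's formula, the trace
function of $\sgn$ is $(-1)^{\deg M}\mu(M)$. The modified sum is thus
$$\sum_{j+m=n}(-1)^m j\sum_{a\in Y_\alpha(\fq)}
\tr(\operatorname{Frob}_a,\FF_\alpha)\;,\qquad\alpha=(j,\beta,m)\;.$$
The complex $\FF_\alpha$ also has weights $\le0$. By the Lefschetz trace
formula, Deligne's theorem \cite[3.3.1]{Deligne} and
Proposition~\ref{dictionary}(ii), the inner sum has absolute value at most
$$q^{(n+\beta)/2}\sum_rq^{r/2}\dim\Tor^A_{r,\alpha}\;.$$
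For $m\le1$ this is zero by Lemma~\ref{small m}, since $\min(n,\beta)=\beta$ is
odd. For $m\ge2$ we apply Proposition~\ref{betti}, with
$\wt(\alpha)=x^\beta y^{n-\beta}$. Summing over $j$ gives the claim.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Sieving for squarefree polynomials}
As in \cite{Rudnick}, we start from the explicit formula
$$\tr\Theta_Q^n=-q^{-n/2}\sum_{\deg F=n}\Lambda(F)\leg QF\;.$$
Let $F$ be a power of a prime of degree $d$. Comparing Euler products gives
$$\sum_{Q\text{ squarefree}}\leg QFu^{\deg Q}
=\frac{1-qu^2}{1-u^{2d}}\sum_B\leg BFu^{\deg B}\;.$$
We take the coefficient of $u^{2g+1}$, and estimate trivially all terms of
$(1-u^{2d})^{-1}$ but the first:
$$\sum_{Q\in\mathcal H_{2g+1}}\leg QF
=\sum_{\deg B=2g+1}\leg BF-q\sum_{\deg B=2g-1}\leg BF+O(q^{2g+1-2d})\;.$$
The primes of degree $d$ have total weight $\Lambda$ at most $q^d$, so the
errors add up to $O(q^{2g})$. As $\#\mathcal H_{2g+1}=(q-1)q^{2g}$, we get
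$$\ave{\tr\Theta_Q^n}
=-\frac{\Sigma(2g+1;n)-q\,\Sigma(2g-1;n)}{(q-1)\,q^{2g+n/2}}+O(q^{-n/2})\;.$$
For $n>2g$, Proposition~\ref{double sum} applies to both sums, and
$q^{-n/2}\le q^{-g}$. This proves Theorem~\ref{main}. \qed

\subsection{Proof of Corollary~\ref{range}}
For $n\le2g$ the claim is contained in \eqref{rudnick}. For $n>2g$ we have
$\mathcal M_g(n)\ll gq^{-g}$, so we need only bound the mean.

Let $s=\sigma(q)-1$, so that $s>1$, and put
$$x_0=e^{-\arsinh s}=\sqrt{1+s^2}-s,\qquad
y=e^{-\arsinh(1/s)}=\frac{\sqrt{1+s^2}-1}{s}\;.$$
Then $x_0+y+x_0y=1$, and $x_0y^s=q^{-1/2}$ by \eqref{def sigma}. In particular
$y>x_0>q^{-1/2}$. The first relation implies $x_0y\le3-2\sqrt2$. Also
$y^{-s}<e$, and hence
$$q^{1/2}x_0^2y=x_0y\cdot y^{-s}<(3-2\sqrt2)\,e<1\;.$$
So \eqref{conditions} holds for every $x<x_0$ close enough to $x_0$. For
$2g<n\le2\sigma g$, Theorem~\ref{main} now gives
$$\ave{\tr\Theta_Q^n}\ll
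g^2\Big(\frac{x_0}x\,y^{\,\sigma(q)-\sigma}\Big)^{2g}\;.$$
Since $y<1$ and $\sigma<\sigma(q)$, we may choose $x$ so that the expression in
parentheses is less than $1$. This proves the corollary. \qed

\end{document}
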